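\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\newtheorem{rk}[teo]{Remark}
\newtheorem{ex}[teo]{Example}

\def\<{\langle}
\def\>{\rangle}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\Ker{\operatorname{Ker}}
\def\Fix{\operatorname{Fix}}
\def\Spec{\operatorname{Spec}}
\def\Ad{\operatorname{Ad}}
\def\rad{\operatorname{rad}}
\def\lcm{\operatorname{lcm}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}

\begin{document}

\title[Twisted Burnside theorem and Fitting height]
{The twisted Burnside theorem and the Fitting height of groups with a
fixed-point-free automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves the following long-standing conjecture, the cyclic case of
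the Fitting length conjecture.

If a finite group has a fixed-point-free automorphism of order $n$, then its
Fitting height is at most the number of prime factors of $n$, counted with
multiplicity.

The bound is attained for every $n$. It was known when $n$ is coprime to the
order of the group, whereas in general only a quadratic bound was available.
The proof follows the periodic
points of the dual map, with their intertwining operators, down the Fitting
series.

We also treat automorphisms with fixed points, and obtain a sharp logarithmic
bound for automorphisms that satisfy a polynomial identity.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and formulation of results}

\begin{dfn}
An automorphism $\phi$ of a finite group $G$ is \emph{fixed-point-free} if it
fixes only the identity element. Its \emph{Reidemeister number} $R(\phi)$ is
the number of orbits of the action $x\mapsto gx\phi(g)^{-1}$ of $G$ on itself.
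For solvable $G$, the \emph{Fitting height} $h(G)$ is the least length of a
normal series with nilpotent factors. We write $\Omega(n)$ for the number of
prime factors of $n$, counted with multiplicity.
\end{dfn}

Let $\wh G$ be the set of classes of irreducible complex representations of
$G$, and let $\wh\phi(\rho)=\rho\circ\phi$ be the dual map. The twisted Burnside
theorem states that
\begin{equation}\label{eq:tb}
R(\phi)=\#\Fix(\wh\phi).
\end{equation}
For finite groups see Fel'shtyn and Hill \cite{FH}. Fel'shtyn and Troitsky
\cite{FT} proved it for finitely generated groups of type I by attaching to
each fixed point of $\wh\phi$ its intertwining operator. They then used the
periodic points of $\wh\phi$ to obtain congruences for the numbers
$R(\phi^k)$. The same objects appear in our proof, which uses (\ref{eq:tb}) for finite Abelian groups.

\begin{rk}\label{rk:fpf}
The orbit of the identity has $|G|/|\Fix(\phi)|$ elements. So $\phi$ is
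fixed-point-free exactly when $R(\phi)=1$. By (\ref{eq:tb}), this says that
$\wh\phi$ fixes only the trivial representation. The property passes to
invariant subgroups and quotients. It also gives an invariant Sylow
$p$-subgroup for each $p$: if $\phi(S)=gSg^{-1}$, write $g=\phi(x)^{-1}x$;
then $xSx^{-1}$ is invariant.
\end{rk}

By a theorem of Rowley \cite{Rowley}, a finite group with a fixed-point-free
automorphism is solvable. This is our only use of the classification of finite
simple groups.

\begin{teo}[Main Theorem]\label{teo:main}
Let $G$ be a finite group with a fixed-point-free automorphism $\phi$ of order
$n$. Then
$$
h(G)\le\Omega(n).
$$
\end{teo}

By a \emph{$\phi$-chief series} of $G$ we mean a maximal chain of normal
$\phi$-invariant subgroups. Let $\kappa(\phi)$ be the number of its factors on
which $\phi$ has a non-trivial fixed point. By the Jordan--H\"older theorem this
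number does not depend on the series.

\begin{teo}[Automorphisms with fixed points]\label{teo:fixed}
Let $G$ be a finite solvable group, and let $\phi$ be an automorphism of order
$n$ that leaves invariant a Sylow $p$-subgroup for every prime $p$. Then
$$
h(G)\le\Omega(n)+\kappa(\phi).
$$
\end{teo}

\begin{teo}[Polynomial identities]\label{teo:poly}
Let $\phi$ be a fixed-point-free automorphism of a finite group $G\ne1$. Let
$f\in\Z[X]$ be a primitive polynomial such that $f(\phi)=0$ on every
characteristic elementary Abelian section of $G$. Then
$$
h(G)\le 1+\log_2\deg f.
$$
\end{teo}

All three bounds are attained.

For prime $n$, Theorem \ref{teo:main} is Thompson's theorem \cite{Thompson}.
For $(n,|G|)=1$ it is due to Berger \cite{Berger}, following work of Shult
\cite{Shult} and others; see the survey \cite{Turull}. Without coprimeness,
Dade \cite{Dade} obtained a bound exponential in $\Omega(n)$, and Jabara
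\cite{Jabara} reduced it to $7\Omega(n)^2$. The conjectured bound was known in
special cases. These include products of two or three distinct primes
\cite{Cheng,EG04}, and square-free $n$ coprime to $6$ when $|G|$ is odd
\cite{EG08}.

The closest result known to us is that of Ercan and G\"ulo\u glu \cite{EG24},
who proved $h(G)\le2\Omega(n)$ for groups of odd order. They also proved a
form of Theorem \ref{teo:fixed} for groups of odd order with an invariant
Sylow system, again with $2\Omega(n)$ in place of $\Omega(n)$. In the situation
of Theorem \ref{teo:poly}, Khukhro and Moens \cite{KM} obtained a bound
quadratic in $\deg f$.

Several of our tools are classical. The reduction to groups of class two, and
the use of the dimension of a commutant to count eigenvalues, come from Hall
and Higman \cite{HH}. The chains of Section \ref{sec:solv} are a variant of
Dade's Fitting chains \cite{Dade}, and tensor induction was used in this
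subject by Berger. The new ingredient is the quantity carried along the chain:
a regular polygon in the spectrum attached to a periodic point of the dual map.
It survives a change of characteristic, and its number of vertices gains a
prime factor at each fixed-point-free step.

Section \ref{sec:dual} introduces these polygons. We study them first for
Abelian groups (Section \ref{sec:abel}) and for Heisenberg groups (Section
\ref{sec:heis}), and combine the two cases in Section \ref{sec:ext}. Theorems
\ref{teo:main} and \ref{teo:fixed} are proved in Section \ref{sec:solv}.
Section \ref{sec:ex} contains examples and a question, and Section
\ref{sec:poly} the proof of Theorem \ref{teo:poly}.

\section{Periodic points of the dual map}\label{sec:dual}

Let $P$ be a finite group with an automorphism $\phi$. We write $P\<\phi\>$ for
the semidirect product of $P$ with an infinite cyclic group generated by
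$\phi$. All modules are finite-dimensional.

A \emph{$d$-gon} is the set of complex roots of $X^d-c$, for some $c\ne0$. It
contains a $d_1$-gon whenever $d_1\mid d$, and its $m$-th powers form a
$d/(d,m)$-gon. We shall often use two facts about invertible operators over an
algebraically closed field.
\begin{itemize}
\item[(a)] Suppose that $T$ permutes cyclically the summands of
$V_0\oplus\dots\oplus V_{m-1}$, and that $f$ is the minimal polynomial of $T^m$
on $V_0$. Then $T$ has minimal polynomial $f(X^m)$. In particular, over $\C$ a
$D$-gon in $\Spec(T^m|_{V_0})$ gives an $mD$-gon in $\Spec T$.
\item[(b)] An operator $A\otimes B$ has an invariant subspace on which it acts
as a non-zero multiple of $A$. (Take an eigenvector of $B$.)
\end{itemize}

\begin{dfn}
Let $\xi\in\wh P$ have least period $s$ under $\wh\phi$. Let $J$ be an
invertible operator, unique up to a scalar, with
$$
\xi(\phi^s(x))=J\xi(x)J^{-1},\qquad x\in P.
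$$
We say that $\xi$ \emph{carries a $d$-gon} (with respect to $\phi$) if the set
$$
\Sigma(\xi)=\{z\in\C : z^s\in\Spec J\}
$$
contains a $d$-gon.
\end{dfn}

Thus $\xi$ always carries an $s$-gon. Some power of $J$ is scalar, so we may
normalize $J$ to have finite order.

\begin{lem}\label{lem:gon}
\begin{enumerate}
\item $\xi$ carries a $d$-gon if and only if the spectrum of $\phi$ contains a
$d$-gon in every complex $P\<\phi\>$-module containing $\xi$.
\item If $\xi$ carries a $d$-gon, then so does every point of its
$\wh\phi$-orbit, and $\xi$ carries a $d/(d,m)$-gon with respect to $\phi^m$.
\item Let $P$ be nilpotent of class at most $2$. If $\xi$ carries a $d$-gon,
then so does every $\zeta\in\wh P$ with $\Ker\zeta=\Ker\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) On the $\xi$-isotypic component of such a module, $\phi^s$ has the form
$J\otimes B$. The $s$ translates of this component form a direct sum. By (a)
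and (b), the spectrum of $\phi$ contains a non-zero multiple of $\Sigma(\xi)$.
Conversely, extend $\xi$ to $P\<\phi^s\>$ by $J$ and induce. In the resulting
module the spectrum of $\phi$ equals $\Sigma(\xi)$.

(2) The first assertion follows from (1). For the second, take any
$P\<\phi^m\>$-module $V$ containing $\xi$ and induce it to $P\<\phi\>$. The
spectrum of $\phi$ there contains a $d$-gon, whose $m$-th powers lie in
$\Spec(\phi^m|_V)$.

(3) A faithful irreducible character of a group of class at most $2$ vanishes
off the center \cite[Theorem 2.31]{Isaacs}. So it is determined by a faithful
character of the center, which is cyclic. Hence $\zeta$ and $\xi$ are conjugate
under a field automorphism of $\C$. Such an automorphism preserves periods,
sends intertwining operators to intertwining operators, and sends $d$-gons to
$d$-gons.
\end{proof}

Now let $q$ be a prime not dividing $|P|$, and put $F=\ov\F_q$. Fix a valuation
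ring $\mathcal O$ of $\ov{\mathbb Q}$ with residue field $F$. Reduction
$\xi\mapsto\ov\xi$ is a bijection from $\wh P$ onto the set of irreducible
$FP$-modules. It respects automorphisms, kernels and restriction to subgroups
\cite[\S15.5]{Serre}. We say that $\xi$ \emph{occurs} in an $\F_qP$-module $U$
if $\ov\xi$ is a constituent of $U_F=U\otimes F$.

In the next lemma $q$ is allowed to divide $d$.

\begin{lem}\label{lem:red}
Suppose that $\xi$ carries a $d$-gon. Then on every $F[P\<\phi\>]$-module
containing $\ov\xi$, the minimal polynomial of $\phi$ is divisible by $X^d-c$
for some $c\in F^*$.
\end{lem}

\begin{proof}
The operators $\xi(x)$ and $J$ generate a finite group, so we can write them as
$k\times k$ matrices over $\mathcal O$. Let $f$ be the minimal polynomial of
$J$. We claim that $\ov f$ is the minimal polynomial of $\ov J$.

The algebra $M_k(F)=\ov\xi(FP)$ is a $\phi^s$-invariant direct summand of $FP$,
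and $\phi^s$ acts on it as conjugation by $\ov J$. Hence every matrix commuting
with $\ov J$ is the image of a $\phi^s$-fixed element of $FP$. Such an element
is a combination of orbit sums, so it lifts to a fixed element of
$\mathcal OP$. Thus every matrix commuting with $\ov J$ lifts to a matrix
commuting with $J$. Writing $Z(\cdot)$ for the commutant, we obtain
\begin{equation}\label{eq:comm}
\dim Z(\ov J)\le\dim Z(J).
\end{equation}

For a $k\times k$ matrix $A$ over a field, let $\Delta_i(A)$ be the monic
greatest common divisor of the $i\times i$ minors of $X-A$. The invariant
factors of $A$ are $f_j=\Delta_j/\Delta_{j-1}$, and the classical formula of
Frobenius gives
$$
\dim Z(A)=\sum_{j=1}^k(2(k-j)+1)\deg f_j
=k+2\sum_{i=1}^{k-1}\deg\Delta_i(A).
$$
The roots of $\Delta_i(J)$ are roots of unity. So $\Delta_i(J)$ lies in
$\mathcal O[X]$ and, being monic, divides the minors there. Its reduction
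therefore divides $\Delta_i(\ov J)$. By (\ref{eq:comm}) these two polynomials
are equal for every $i$. The minimal polynomial is $\Delta_k/\Delta_{k-1}$, so
the claim follows.

By assumption $f(X^s)$ is divisible by $X^d-c_0$ for a root of unity $c_0$.
Hence $\ov f(X^s)$ is divisible by $X^d-\ov{c_0}$. As in Lemma
\ref{lem:gon}(1), the given module has a subspace on which the minimal
polynomial of $\phi$ is proportional to $\ov f(X^s/a)$, for some $a\in F^*$.
It remains to rescale $X$.
\end{proof}

\section{Abelian case}\label{sec:abel}

As before, $F=\ov\F_q$.

\begin{lem}\label{lem:root}
Let $c\in F^*$ have order $e$, and let $\ell$ be the largest power of $q$
dividing $d$. Then $X^d-c$ is divisible by $(X-\mu)^\ell$ for some
$\mu\in F^*$ of order $de/\ell$.
\end{lem}

\begin{proof}
We have $X^d-c=(X^{d/\ell}-c_1)^\ell$, where $c_1$ has order $e$. Raising to the
power $d/\ell$ maps the cyclic subgroup of $F^*$ of order $de/\ell$ onto
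$\<c_1\>$. Under an epimorphism of finite cyclic groups, every generator is the
image of a generator.
\end{proof}

\begin{lem}\label{lem:abel}
Let $\phi$ be an automorphism of an elementary Abelian $q$-group $U$. Suppose
that its minimal polynomial is divisible by $X^d-c$, where $c\in F^*$ has order
$e$. Then every faithful complex representation of $U$ contains a non-trivial
character which carries a $de$-gon.
\end{lem}

\begin{proof}
The non-trivial characters in the representation span the dual $\F_q$-space
$\wh U$. Let $m_1,\dots,m_r$ be their periods. The maps $\phi$ and $\wh\phi$
have the same minimal polynomial, and it divides the least common multiple of
the polynomials $X^{m_j}-1$. So the factor $(X-\mu)^\ell$ of Lemma
\ref{lem:root} divides one of them, say $X^m-1$. Then the coprime numbers
$de/\ell$ and $\ell$ both divide $m$. The corresponding character carries an
$m$-gon, hence a $de$-gon.
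\end{proof}

If $\phi$ is fixed-point-free on $U$, then $c\ne1$, and so $de>d$.

\section{Heisenberg case}\label{sec:heis}

In this section $E$ is a finite $q$-group with a central subgroup $C$ such that
$W=E/C$ is elementary Abelian. We fix a character $\lambda$ of $C$ for which
the alternating form
$$
\beta(xC,yC)=\lambda([x,y])
$$
is non-degenerate. Its values are $q$-th roots of unity, and we regard it as an
$\F_q$-bilinear form.

By the finite Stone--von Neumann theorem, $E$ has exactly one irreducible
representation $(\rho,V)$ in which $C$ acts by $\lambda$. The images of a
transversal of $C$ form a basis of $\operatorname{End}V$. In particular,
$\dim V$ is a power of $q$.

Let $b$ be an automorphism of $E$ preserving $C$ and $\lambda$. Then $\rho$ is
a fixed point of $\wh b$. Let $J$ be its intertwining operator, so that
$\rho(b(x))=J\rho(x)J^{-1}$. We give two ways of finding polygons in $\Spec J$.
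The first rests on an elementary lemma.

\begin{lem}\label{lem:shift}
Let $A$ be an invertible diagonalizable operator on a complex space $V_0$ of
dimension at least $2$, and let $\Spec A$ contain an $r$-gon. Then the spectrum
of the operator
$$
T(v_0\otimes\dots\otimes v_{t-1})=Av_{t-1}\otimes v_0\otimes\dots\otimes v_{t-2}
$$
on $V_0^{\otimes t}$ contains an $rt$-gon.
\end{lem}

\begin{proof}
It is enough to find an eigenvector $x$ of $T^{rt}$ for which
$x,Tx,\dots,T^{rt-1}x$ are independent. If $r=1$, take independent eigenvectors
$v,v'$ of $A$ and put $x=v'\otimes v^{\otimes(t-1)}$.

If $r>1$, let $v$ be a sum of eigenvectors, one for each vertex of the $r$-gon.
Then $v,Av,\dots,A^{r-1}v$ are independent and $A^rv$ is a multiple of $v$. For
$x=v^{\otimes t}$ we have
$$
T^{jt+i}x=(A^{j+1}v)^{\otimes i}\otimes(A^jv)^{\otimes(t-i)},
\qquad 0\le i<t,\quad 0\le j<r.
$$
Up to scalars these are distinct members of a tensor basis, and $T^{rt}x$ is a
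multiple of $x$.
\end{proof}

\begin{lem}\label{lem:inherit}
Let $P$ be a $p$-group of class at most $2$, where $p\ne q$, with an
automorphism also denoted by $b$. Suppose that the action of $b$ on $E$ extends
to an action of $P\<b\>$ in which $P$ centralizes $C$. Let $\xi\in\wh P$ be
non-trivial and carry a $\delta$-gon with respect to $b$. Suppose that
$K=\Ker\xi$ is the kernel of an irreducible $\F_qP$-submodule of $W$. Then
$\Spec J$ contains a $\delta$-gon.
\end{lem}

\begin{proof}
Let $t$ be the length of the $b$-orbit of $K$. For $0\le j<t$, let $W_j$ be the
sum of the irreducible $P$-submodules of $W$ with kernel $b^j(K)$. Let $W'$ be
the sum of those with other kernels. The form $\beta$ is $P$-invariant, and dual
modules have equal kernels. Hence
$$
W=W_0\perp\dots\perp W_{t-1}\perp W'.
$$
The automorphism $b$ permutes the $W_j$ cyclically and preserves $W'$.

Let $E_j$ be the preimage of $W_j$ in $E$. Then
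$V=V_0\otimes\dots\otimes V_{t-1}\otimes V'$, where $V_j$ is the irreducible
representation of $E_j$ over $\lambda$. Conjugation by $J$ permutes the
algebras $\operatorname{End}V_j$ cyclically and preserves
$\operatorname{End}V'$. Identify each $V_j$ with $V_0$ by means of these
isomorphisms. Then $J=T\otimes J'$, where $T$ is as in Lemma \ref{lem:shift} and
$A$ is an intertwining operator for $b^t$ on $V_0$.

The group $P$ fixes the class of $V_0$, so its intertwining operators form a
projective representation of $P$ on $V_0$. Since $\dim V_0$ is coprime to
$|P|$, this lifts to a unique linear representation $\pi$ with $\det\pi=1$. By
uniqueness,
$$
A\pi(x)A^{-1}=\pi(b^t(x)),\qquad x\in P.
$$
Thus $V_0$ is a $P\<b^t\>$-module.

The group $K$ centralizes $W_0$ and $C$, hence $E_0$ by coprimeness. So $\pi(K)$
consists of scalars of $p$-power order and determinant $1$, and is trivial.
Conversely, $\Ker\pi$ acts trivially on $W_0$. Therefore $\Ker\pi=K$. The
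non-trivial $p$-group $P/K$ has cyclic center, hence a unique minimal normal
subgroup. It follows that some irreducible constituent $\zeta$ of $\pi$ has
kernel exactly $K$.

By Lemma \ref{lem:gon}(3), $\zeta$ carries a $\delta$-gon with respect to $b$.
By parts (2) and (1) of that lemma, $\Spec A$ contains a
$\delta/(\delta,t)$-gon. Lemma \ref{lem:shift} and fact (b) now give an
$\lcm(\delta,t)$-gon in $\Spec J$.
\end{proof}

The second way is a count of Hall--Higman type.

\begin{lem}\label{lem:count}
Let $\mu\in F^*$ have order $N>1$, and let $\ell\ge1$ be a power of $q$.
Suppose that $b$ has on $W_F$ at least two Jordan blocks with eigenvalue $\mu$
and size at least $\ell$. Then $\Spec J$ contains an $N\ell$-gon.
\end{lem}

\begin{proof}
Put $D=N\ell$. Let $g$ be the minimal polynomial of $\mu$ over $\F_q$, and put
$z=q^{\deg g}$, so that $z\ge N+1\ge3$. By assumption $W$ has a $b$-invariant
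subspace
$$
W_0\cong\bigl(\F_q[X]/(g^\ell)\bigr)^2,\qquad |W_0|=z^{2\ell}.
$$
On $W_0$ we have $b^D=1$, and $b-1$ is invertible.

Let $\mathcal A\subset\operatorname{End}V$ be the span of the $\rho(x)$ with
$xC\in W_0$. It is a semisimple algebra and a direct sum of $|W_0|$ lines,
which $\Ad J$ permutes as $b$ permutes $W_0$. The scalars by which $\Ad J^D$
acts on these lines form a $b$-invariant character of $W_0$. This character is
trivial because $b-1$ is invertible. So $J^D$ centralizes $\mathcal A$.

We estimate the dimension of the fixed algebra $\mathcal A^J$ in two ways.
First, it is at most the number of $b$-orbits in $W_0$, which equals
$$
\frac{|W_0|}{D}(1+\varepsilon),\qquad
\varepsilon=\sum_{j=1}^{D-1}\frac{|\Fix(b^j|_{W_0})|}{|W_0|}.
$$
If $N\nmid j$, then $b^j$ fixes only $0$. For the remaining $\ell-1$ values of
$j$, the multiplicity of $g$ in $X^j-1$ is at most $\ell/2$, so $b^j$ has at
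most $z^\ell$ fixed points. Hence
$$
D\varepsilon\le N(N-1)\ell^2z^{-2\ell}+N\ell(\ell-1)z^{-\ell}.
$$
For $\ell=1$ this is less than $1$. For $\ell\ge2$ the first term is at most
$(\ell z^{1-\ell})^2\le4/9$. The second is at most
$\ell(\ell-1)(z-1)z^{-\ell}\le2\ell(\ell-1)3^{-\ell}\le4/9$. So
$D\varepsilon<1$ in all cases, and
\begin{equation}\label{eq:upper}
\dim\mathcal A^J<\frac{\dim\mathcal A}{D-1}.
\end{equation}

Now suppose that $\Spec J$ contains no $D$-gon. Consider a cycle of $\Ad J$ on
the simple summands of $\mathcal A$. It consists of $t$ copies of $M_r(\C)$,
with $t\mid D$. On the subspace of $V$ belonging to one of these summands,
$J^t$ has the form $A\otimes B$, where $A\in M_r(\C)$ and $A^{D/t}$ is scalar.
If $A$ had $D/t$ distinct eigenvalues, then (a) and (b) would give a $D$-gon in
$\Spec J$. So $A$ has at most $D/t-1$ distinct eigenvalues; in particular
$t<D$. By the Cauchy--Schwarz inequality, the contribution of the cycle to
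$\dim\mathcal A^J$ is
$$
\dim Z(A)\ge\frac{r^2}{D/t-1}\ge\frac{tr^2}{D-1}.
$$
Summing over all cycles contradicts (\ref{eq:upper}).
\end{proof}

\section{Extensions and polygons}\label{sec:ext}

Consider a $\phi$-invariant central extension of finite $q$-groups
$$
1\longrightarrow C\longrightarrow Q\longrightarrow U\longrightarrow1,
$$
where $U$ is elementary Abelian. Let $P$ be a $p$-group of class at most $2$,
$p\ne q$, with an automorphism also denoted by $\phi$. Suppose that the action
of $\phi$ on $Q$ extends to an action of $P\<\phi\>$ in which $P$ centralizes
$C$. The following lemma is the inductive step.

\begin{lem}\label{lem:step}
Suppose that a non-trivial $\xi\in\wh P$ occurs in $U$ and carries a $d$-gon.
Let $\tau$ be a faithful complex representation of $Q$. Then there are a
$\phi$-invariant subgroup $P_1\le Q$, a multiple $d'$ of $d$, and a non-trivial
irreducible constituent $\eta$ of $\tau|_{P_1}$ which carries a $d'$-gon. If
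$\phi$ is fixed-point-free on $Q$, they can be chosen with $d'>d$.
\end{lem}

\begin{proof}
Take an irreducible $P$-submodule of $U$ in which $\xi$ occurs. In the sum of
its $\phi$-translates take an irreducible $P\<\phi\>$-submodule; $\xi$ occurs in
it too. Replacing $Q$ by the preimage of this submodule, we may assume that $U$
is irreducible under $P\<\phi\>$.

Then $U_F$ is a direct sum of Galois conjugate irreducible
$F[P\<\phi\>]$-modules. By Lemma \ref{lem:red}, on each of them the minimal
polynomial of $\phi$ has a divisor $X^d-c$. We can take the constants $c$ to be
Galois conjugate, so that they have a common order $e$. If $\phi$ is
fixed-point-free on $Q$, then it has no eigenvalue $1$ on $U$, and $e>1$.

Suppose that $Q$ is Abelian. Since $P$ fixes no non-zero vector of $U$, coprime
action gives $Q=[Q,P]\times C$. Lemma \ref{lem:abel}, applied to
$P_1=[Q,P]\cong U$, proves the statement with $d'=de$.

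From now on $Q$ is non-Abelian. Put $P_1=Q$, and let $\eta$ be any irreducible
constituent of $\tau$ that is non-trivial on $[Q,Q]$. Let $C$ act in $\eta$ by
the character $\lambda$. Let $m$ be the period of $\lambda$ under $\wh\phi$, and
put $b=\phi^m$.

The form $\beta(xC,yC)=\lambda([x,y])$ on $U$ is non-zero and
$P\<b\>$-invariant. By Clifford's theorem $U$ is a semisimple $P\<b\>$-module.
So $U=\rad\beta\oplus W$ for a non-zero submodule $W$. The preimage $E$ of $W$
in $Q$ satisfies the assumptions of Section \ref{sec:heis}. Let $\rho$ and $J$
be as in that section. Then
\begin{equation}\label{eq:lift}
\text{if $\Spec J$ contains a $D$-gon, then $\eta$ carries an $mD$-gon.}
\end{equation}
To see this, take a complex $Q\<\phi\>$-module containing $\eta$. The
$\lambda$-eigenspace of $C$ is a multiple of $\rho$ as an $E$-module, and $b$
acts on it as $J\otimes B$. Its $m$ translates form a direct sum. Now
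(\ref{eq:lift}) follows from (a), (b) and Lemma \ref{lem:gon}(1).

By Clifford's theorem, every irreducible $P$-submodule of $W$ has the same
kernel as some point of the $\wh\phi$-orbit of $\xi$. By Lemma
\ref{lem:gon}(2), this point carries a $d/(d,m)$-gon with respect to $b$. Lemma
\ref{lem:inherit} and (\ref{eq:lift}) show that $\eta$ carries an
$\lcm(d,m)$-gon. This finishes the proof unless $\phi$ is fixed-point-free on
$Q$ and $m\mid d$. We show that in this remaining case $\eta$ carries a
$de$-gon.

The character $\prod_{j=0}^{m-1}\lambda\circ\phi^j$ of $C$ is fixed by
$\wh\phi$. By (\ref{eq:tb}) it is trivial. Extending $\beta$ to $U_F$, we get
\begin{equation}\label{eq:sum}
\sum_{j=0}^{m-1}\beta(\phi^jx,\phi^jy)=0,\qquad x,y\in U_F.
\end{equation}

Choose an irreducible $P\<\phi\>$-summand $U_0$ of $U_F$ and an irreducible
$P\<b\>$-submodule $Y\subset U_0$ that does not lie in the radical of $\beta$.
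Then $Y$ embeds in $U_F/(\rad\beta)_F\cong W_F$. Let $X^d-c$ divide the minimal
polynomial of $\phi$ on $U_0$. Lemma \ref{lem:root}, applied to $X^{d/m}-c$,
gives a factor $(X-\mu)^\ell$, where $\mu$ has order $N$ and $N\ell=de/m$. Here
$N\ge e>1$.

For an $F[b]$-module $M$, let $\nu(M)$ be the number of Jordan blocks with
eigenvalue $\mu$ and size at least $\ell$. This number is additive, and it does
not increase on passing to a submodule. The space $U_0$ contains the
$F[\phi]$-module $F[X]/(X^d-c)$. As an $F[b]$-module, this is a sum of $m$
copies of $F[X]/(X^{d/m}-c)$. Hence $\nu(U_0)\ge m$.

On the other hand, $U_0$ is the direct sum of some $r\le m$ of the modules
$Y,\phi Y,\dots,\phi^{m-1}Y$. These are isomorphic as $F[b]$-modules, so
$\nu(Y)\ge m/r$. If $r<m$, then $\nu(W_F)\ge\nu(Y)\ge2$.

If $r=m$, then the irreducible module $U_0$ is induced from $Y$. By Frobenius
reciprocity and Schur's lemma, the $P\<b\>$-modules $\phi^jY$, $0\le j<m$, are
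pairwise non-isomorphic. By (\ref{eq:sum}), at least one $\phi^jY$ with $0<j<m$
does not lie in the radical of $\beta$. Thus $Y\oplus\phi^jY$ embeds in $W_F$,
and again $\nu(W_F)\ge2$.

By Lemma \ref{lem:count}, $\Spec J$ contains a $(de/m)$-gon. By (\ref{eq:lift}),
$\eta$ carries a $de$-gon.
\end{proof}

\section{The case of solvable groups}\label{sec:solv}

Let $G$ and $\phi$ be as in Theorem \ref{teo:fixed}, with $h=h(G)\ge1$. We call
a subgroup \emph{admissible} if it is normal and $\phi$-invariant. If $B\le A$
are admissible, then $A/B$ has $\phi$-invariant Sylow subgroups for all primes:
they are the groups $(S\cap A)B/B$, where $S$ is an invariant Sylow subgroup of
$G$.

\begin{lem}\label{lem:chain}
There are admissible subgroups
$$
1=B_h<A_h\le B_{h-1}<A_{h-1}\le\dots\le B_1<A_1\le G
$$
such that the groups $Q_i=A_i/B_i$ have the following properties.
\begin{enumerate}
\item $Q_i$ is a $q_i$-group for a prime $q_i$. It has a central subgroup $C_i$
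such that $U_i=Q_i/C_i$ is a $\phi$-chief factor of $G$. Moreover $C_1=1$.
\item For $i\ge2$ we have $q_{i-1}\ne q_i$, and the action of $\phi$ on $Q_i$
extends to an action of $Q_{i-1}\<\phi\>$. The group $Q_{i-1}$ centralizes
$C_i$ and acts faithfully on $U_i$.
\end{enumerate}
\end{lem}

\begin{proof}
We use descending induction. Suppose that $B_i$ is defined and that $H=G/B_i$
has Fitting height $i$. Let $H=H_1>\dots>H_i>1$ be its lower nilpotent series,
so that $H_{j+1}$ is the intersection of the lower central series of $H_j$. We
shall choose $Q_i$ inside $H_i$. For $i=1$, take any minimal non-trivial
admissible subgroup.

Let $i\ge2$. Take a prime $q=q_i$ dividing the order of the nilpotent group
$H_i$, and let $S$ be the Sylow $q$-subgroup of $H_i$. Let $L$ be the subgroup
generated by the $q'$-elements of $H_{i-1}$. Since $[S,H_{i-1}]=S$ and
$H_{i-1}/L$ is a $q$-group, $L$ does not centralize $S$. Choose an admissible
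subgroup $Q_i\le S$ that is minimal subject to not being centralized by $L$.
Let $C_i$ be the centralizer of $L$ in $Q_i$.

Every admissible subgroup of $H$ properly contained in $Q_i$ lies in $C_i$. So
$U_i$ is a $\phi$-chief factor. A $q'$-element that centralizes both $U_i$ and
$C_i$ centralizes $Q_i$, so $L$ acts non-trivially on $U_i$. It follows that
$Q_i=[Q_i,L]\le L$. In particular, $C_i$ is central in $Q_i$.

Let $B_{i-1}$ be the centralizer of $U_i$ in $G$. Its image in $H$ contains the
nilpotent group $H_i$, and hence $Q_i$, but does not contain $H_{i-1}$. So
$G/B_{i-1}$ has Fitting height $i-1$, and the last non-trivial term of its lower
nilpotent series is the image $M$ of $H_{i-1}$. The Sylow $q$-subgroup of $M$ is
admissible, so it acts trivially on the chief factor $U_i$ and is therefore
trivial. Thus $M$ is a $q'$-group, and it is also the image of $L$.

The next step of the induction chooses $Q_{i-1}\le M$. Hence $q_{i-1}\ne q$, and
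$Q_{i-1}$ acts faithfully on $U_i$. It remains to lift this action to $Q_i$. Let
$\ov L$ be the group of automorphisms of $Q_i$ induced by $L$. The kernel of
$\ov L\to M$ centralizes $U_i$ and $C_i$, so it is a $q$-group. The preimage of
$Q_{i-1}$ in $\ov L$ is a quotient of two admissible subgroups of $G$. So it has
a $\phi$-invariant Sylow $q_{i-1}$-subgroup. This subgroup maps isomorphically
onto $Q_{i-1}$ and provides the required action.
\end{proof}

Let $k_i$ be the number of indices $j\le i$ for which $\phi$ is
fixed-point-free on $Q_j$, and put $k_0=0$.

\begin{lem}\label{lem:last}
The minimal polynomial of $\phi$ on $U_h$ is divisible by $X^d-c$ for some
$c\in\ov\F_{q_h}^{\,*}$ and some $d$ with $\Omega(d)\ge k_{h-1}$.
\end{lem}

\begin{proof}
For $h=1$ take $d=1$. Let $h\ge2$. For $i=1,\dots,h-1$ we construct a
$\phi$-invariant subgroup $P_i\le Q_i$ and a non-trivial $\xi_i\in\wh{P_i}$
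which occurs in $U_{i+1}$ and carries a $d_i$-gon, where $\Omega(d_i)\ge k_i$.

Take $P_1=Q_1$. Let $\xi_1$ be a non-trivial character occurring in $U_2$, and
let $d_1$ be its period. If $k_1=1$, then $d_1>1$ by (\ref{eq:tb}).

Suppose that $\xi_i$ has been constructed and $i\le h-2$. The faithful
$Q_{i+1}$-module $U_{i+2}\otimes\ov\F_{q_{i+2}}$ is the reduction of a faithful
complex representation $\tau$. The group $P_i$ has class at most $2$ by Lemma
\ref{lem:chain}(1). So Lemma \ref{lem:step} applies to $P_i$, $Q_{i+1}$, $\xi_i$
and $\tau$. It gives $P_{i+1}$, $\xi_{i+1}$ and a multiple $d_{i+1}$ of $d_i$,
which is a proper multiple if $k_{i+1}>k_i$.

Finally, apply Lemma \ref{lem:red} to $\xi_{h-1}$ and $U_h$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{teo:main} and \ref{teo:fixed}]
We may assume that $G\ne1$. Let $d$ and $c$ be as in Lemma \ref{lem:last}, and
let $e$ be the order of $c$. Modulo $X^d-c$ the element $X$ has order $de$.
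Since $X^d-c$ divides $X^n-1$, it follows that $de\mid n$. If $\phi$ is
fixed-point-free on $Q_h$, then $e>1$. Therefore $\Omega(n)\ge k_h$.

Refine the series of Lemma \ref{lem:chain} to a $\phi$-chief series. If $\phi$
has a non-trivial fixed point on $Q_i$, then it has one on a factor between
$B_i$ and $A_i$. So $h-k_h\le\kappa(\phi)$, which proves Theorem
\ref{teo:fixed}.

If $\phi$ is fixed-point-free on $G$, then $G$ is solvable by Rowley's theorem.
By Remark \ref{rk:fpf}, Theorem \ref{teo:fixed} applies with $\kappa(\phi)=0$.
This proves Theorem \ref{teo:main}.
\end{proof}

\section{Examples and their discussion}\label{sec:ex}

The following standard construction shows that Theorem \ref{teo:main} is sharp
for every $n$.

\begin{ex}\label{ex:sharp}
Write $n=r_1\cdots r_h$ with primes $r_i$, and put $n_0=1$ and
$n_i=r_1\cdots r_i$. Choose distinct primes $q_i\equiv1\pmod{r_i}$ and elements
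$c_i\in\F_{q_i}^*$ of order $r_i$. Start with $G_0=1$, and suppose that $\phi$
has order $n_{i-1}$ on $G_{i-1}$. Let $V_i$ be the
$\F_{q_i}[G_{i-1}\<\phi\>]$-module induced from the character
$\phi^{n_{i-1}}\mapsto c_i$ of the central subgroup $\<\phi^{n_{i-1}}\>$. Put
$G_i=V_i\rtimes G_{i-1}$.

Since $\phi^{n_{i-1}}=c_i\ne1$ on $V_i$, the automorphism $\phi$ is
fixed-point-free of order $n_i$ on $G_i$. The group $G_{i-1}$ acts faithfully
and coprimely on $V_i$, so $V_i$ is the Fitting subgroup of $G_i$. Hence
$h(G_h)=h=\Omega(n)$.
\end{ex}

The next example is a classical exceptional case of Hall--Higman theory.

\begin{ex}
Consider $Q_8\rtimes\Z/3=SL_2(3)\subset SL_2(7)$ acting on $\F_7^2$. An element
$\phi$ of order $3$ acts on $G=\F_7^2\rtimes Q_8$. The only $\phi$-chief factor
with non-trivial fixed points is the center of $Q_8$. Here $h(G)=2$ and
$\Omega(3)=\kappa(\phi)=1$, so equality holds in Theorem \ref{teo:fixed}.

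The two-dimensional representation of $Q_8$ carries no $3$-gon. Thus one Jordan
block is not enough in Lemma \ref{lem:count}. In the proof of Lemma
\ref{lem:step}, the second block comes from the absence of non-trivial fixed
characters of the central subgroup $C$.
\end{ex}

The Fitting length conjecture is also stated for nilpotent groups of
automorphisms. Our argument uses cyclicity in an essential way, already in
Lemma \ref{lem:abel}, and it does not decide that more general statement. The
next case would be the following.

\smallskip\noindent{\bf Question.}
Let a non-cyclic finite Abelian group $A$ act on a finite solvable group $G$
with no common fixed point other than the identity. Is $h(G)\le\Omega(|A|)$,
even when $|A|$ and $|G|$ are not coprime?

\section{Polynomial identities of automorphisms}\label{sec:poly}

Lemma \ref{lem:last} bounds the degree of a minimal polynomial from below, and
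this gives the last theorem.

\begin{proof}[Proof of Theorem \ref{teo:poly}]
Since $\phi$ is fixed-point-free, $k_{h-1}=h-1$. By Lemma \ref{lem:last}, the
minimal polynomial of $\phi$ on $U_h$ has degree at least $d\ge2^{h-1}$. Take a
characteristic series of $G$ with elementary Abelian factors. By the
Jordan--H\"older theorem, $U_h$ is isomorphic as a $\phi$-module to a section of
one of these factors. Hence $f(\phi)=0$ on $U_h$. Since $f$ is primitive, it is
non-zero modulo $q_h$, and so $\deg f\ge2^{h-1}$.
\end{proof}

\begin{rk}
Take all $r_i=2$ in Example \ref{ex:sharp}. Then $X^{2^{i-1}}+1$ annihilates
$V_i$. By the Chinese remainder theorem there is a monic $f\in\Z[X]$ of degree
$2^{h-1}$ that is divisible by $X^{2^{i-1}}+1$ modulo $q_i$ for every $i$. So
the bound of Theorem \ref{teo:poly} is attained for every $h$.
\end{rk}

\end{document}
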